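\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Anderson localisation in the BTM at low temperature]{Complete Anderson localisation in the Bouchaud \\ trap model at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectrum of the Bouchaud trap model on $\Z^d$. For $d=2,3$ and Pareto traps of small index, we prove that the generator almost surely has a complete basis of exponentially decaying eigenfunctions. For smooth slowly varying tails the same holds near the bottom of the spectrum, and it holds in all higher dimensions if the tail varies slowly enough. For $d\ge3$ we also determine the rate at which the localisation length diverges at zero energy. In particular, a three-dimensional harmonic crystal with sufficiently heavy-tailed i.i.d.\ masses has no extended modes, even at low frequency. The mechanism is that deep traps screen the eigenfunctions, while the effects of the nearly resonant traps cancel.
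\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Bouchaud trap model}
Let $d\ge2$, and let $\sigma=\{\sigma_x\}_{x\in\Z^d}$ be a \textit{trapping landscape} of i.i.d.\ random variables in $[1,\infty)$, with law $\bP$. The Bouchaud trap model (BTM) is the Markov chain that jumps from $x$ to each neighbouring site at rate $1/(2d\sigma_x)$. Its generator is $-\cL$, where
\[ \cL:=-\sigma^{-1}\Delta,\qquad \Delta f(x):=\frac1{2d}\sum_{y\sim x}\big(f(y)-f(x)\big). \]
The operator $\cL$ is self-adjoint on $\ell^2(\sigma)$, the space of functions with $\sum_x\sigma_x|f(x)|^2<\infty$. Its spectrum is almost surely the interval $[0,2/\operatorname{ess\,inf}\sigma_0]\subseteq[0,2]$. In Bouchaud's original model the traps are Pareto, $\bP(\sigma_0>u)=u^{-\alpha}$, and the index $\alpha$ is the temperature; see \cite{BC06}.

The same operator governs the \textit{harmonic crystal with random masses} $\sigma_x$, whose equation of motion is
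\begin{equation}\label{eq:wave}
\sigma_x\,\partial_t^2f_t(x)=\Delta f_t(x).
\end{equation}
A solution of
\begin{equation}\label{eq:eig}
-\Delta f=\lambda\sigma f
\end{equation}
is thus both a relaxation mode of the BTM on the time-scale $1/\lambda$ and a vibration of the crystal at frequency $\sqrt\lambda$.

\subsection{Localisation in the BTM}
On the integers, heavy-tailed traps localise the probability mass of the BTM. This was discovered for regularly varying traps in \cite{FIN99}. For slowly varying traps, Muirhead \cite{M15} proved that two sites carry almost all of the mass with high probability, and almost sure results on the half-line were obtained in \cite{CM17}. This form of localisation disappears when $d\ge2$. For instance, with Pareto traps of any index $\alpha\in(0,1)$, the quenched scaling limit is the fractional kinetics process, whose marginals have no atoms \cite{BC07}.

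One can still ask whether the relaxation modes are localised, that is, whether $\cL$ exhibits \textit{Anderson localisation}. The modes that matter for the long-time dynamics are those with $\lambda$ near zero, and the nature of the spectrum at this edge is one of the questions raised by Ben Arous and \v Cern\'y \cite[Section 2.2]{BC06}. Eigenvalue asymptotics have since been obtained on $\Z$ \cite{Fag12}, and for the principal eigenvalue in boxes of $\Z^d$ \cite{Mou10}. The eigenfunctions have been studied numerically in \cite{FS14}.

The standard theory of localisation does not apply at this edge. Constants solve \eqref{eq:eig} at $\lambda=0$ in every landscape, and the potential $\lambda\sigma_x$ tends to zero in probability as $\lambda\to0$, however strong the disorder. Accordingly, localisation of classical waves in $d\ge2$ has been proved at high frequency and near other band edges \cite{Far87,FK96,AFJQU}. The low-frequency modes of a three-dimensional crystal with light-tailed masses are expected to be extended at any disorder \cite{JSS83,CKRDLS}. (Pure point spectrum at every disorder was recently announced in \cite{OAI} for the two-dimensional Anderson model with uniform potential. That is a different operator, and our main interest is in $d=3$.)

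We show that sufficiently heavy tails localise the whole spectrum. To our knowledge, this is the first proof of localisation down to zero frequency for a crystal with i.i.d.\ masses in dimension three or higher.

\subsection{Our results}
As in \cite{M15}, write $L(u):=1/\bP(\sigma_0>u)$. We assume throughout that $L=1$ on $(0,1]$, and that $L$ is finite and $C^2$ on $[1,\infty)$. The \textit{local index} of the tail is
\[ \kappa(u):=uL'(u)/L(u). \]
Pareto traps have $\kappa\equiv\alpha$, and $L$ is slowly varying if $\kappa(u)\to0$. Let $g_r:=(-\Delta+r^{-2})^{-1}(0,0)$. For $r\ge1$ we have $g_r\ge1/2$, with $g_r\asymp\log(er)$ if $d=2$ and $g_r\asymp1$ if $d\ge3$. Define the length and the level
\[ \xi_\lambda:=\min\Big\{r\ge1:\ r^2\ge g_r\,L\big(1/(\lambda g_r)\big)\Big\}\quad\text{and}\quad \ell_\lambda:=1/(\lambda g_{\xi_\lambda}). \]
Both diverge as $\lambda\to0$. They are the analogues of the scales $r_t$ and $\ell_t$ of \cite{M15} at time $t=1/\lambda$.

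We say that $\cL$ is \textit{localised in} $[0,\lambda_0]$ if there is a $c>0$ such that, almost surely, the spectrum of $\cL$ in $[0,\lambda_0]$ is pure point and simple, and each eigenfunction $\varphi$ with eigenvalue $\lambda\le\lambda_0$ satisfies
\[ \limsup_{|x|\to\infty}\,|x|^{-1}\log|\varphi(x)|\le-c/\xi_\lambda . \]
If this holds with $\lambda_0=2$, we say that $\cL$ is \textit{completely localised}.

\begin{theorem}[Localisation in dimensions two and three]\label{thm:1}
Let $d\in\{2,3\}$. There is an $\eps_0>0$ such that, if
\begin{equation}\label{eq:h1}
\kappa(u)+u|\kappa'(u)|\le\eps_0
\end{equation}
for all $u\ge1$, then $\cL$ is completely localised. If \eqref{eq:h1} holds for all large $u$, then $\cL$ is localised in $[0,\lambda_0]$ for some $\lambda_0>0$.
\end{theorem}

\begin{theorem}[Localisation in all higher dimensions]\label{thm:2}
Let $d\ge3$. There is an $\eps_0>0$ such that both conclusions of Theorem \ref{thm:1} hold with \eqref{eq:h1} replaced by
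\begin{equation}\label{eq:h2}
\kappa(u)\log(eL(u))\le\eps_0 .
\end{equation}
\end{theorem}

The next result shows that $\xi_\lambda$ is the true localisation length.

\begin{theorem}[The localisation length]\label{thm:3}
In the setting of Theorem \ref{thm:1} or \ref{thm:2}, there is a deterministic Borel function $\chi$ such that, almost surely, each eigenfunction $\varphi$ with eigenvalue $\lambda$ satisfies
\[ \limsup_{|x|\to\infty}\,|x|^{-1}\log|\varphi(x)|=-\chi(\lambda). \]
If $d\ge3$, then $\int_1^2\chi(\theta\lambda)\,d\theta\asymp1/\xi_\lambda$ as $\lambda\to0$. If $d=3$ and $\kappa(u)+u|\kappa'(u)|\to0$, then
\[ \int_1^2\big|\,\xi_\lambda\,\chi(\theta\lambda)-\sqrt6\,\big|\,d\theta\to0\quad\text{as }\lambda\to0 . \]
\end{theorem}

\begin{corollary}[Bouchaud's model at low temperature]\label{cor:4}
Let $d\in\{2,3\}$ and $\bP(\sigma_0>u)=u^{-\alpha}$ with $0<\alpha\le\eps_0$. Then $\cL$ is completely localised. As $\lambda\to0$, we have $\xi_\lambda\asymp\lambda^{-\alpha/2}$ if $d=3$, and $\xi_\lambda\asymp\lambda^{-\alpha/2}|\log\lambda|^{(1-\alpha)/2}$ if $d=2$.
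\end{corollary}

\begin{corollary}[Confinement of energy in the crystal]\label{cor:5}
Suppose $\cL$ is completely localised. Almost surely, every solution of \eqref{eq:wave} with $f_0,\partial_tf_0\in\ell^2(\sigma)$ satisfies
\[ \lim_{R\to\infty}\ \sup_{t\in\mathbb R}\sum_{|x|>R}\Big(\sigma_x|\partial_tf_t(x)|^2+\sum_{y\sim x}|f_t(y)-f_t(x)|^2\Big)=0 . \]
\end{corollary}

\begin{remark}
For the slowly varying tails $L(u)=\exp\{(1+\log u)^\beta-1\}$, we obtain localisation near zero for all $\beta\in(0,1)$ if $d=2,3$, and for $\beta<1/2$ in every dimension. For $L(u)=(1+\log u)^\beta$ we obtain it for all $\beta>0$ in every dimension. In both examples localisation is complete if $\beta$ is small. We do not treat Pareto traps in $d\ge4$, and we do not decide whether localisation at the edge persists for all $\alpha<1$.
\end{remark}

\begin{remark}\label{rem:int}
The heuristic picture is as follows. A trap much shallower than $\ell_\lambda$ hardly affects \eqref{eq:eig}. A much deeper trap forces $f$ to be nearly zero at its site, and so acts as an absorbing obstacle. The obstacles have density $p=1/L(\ell_\lambda)$ and capacity $1/g_{\xi_\lambda}$. As in the `crushed ice' problem \cite{RT75}, they generate a mass term $p/g_{\xi_\lambda}=\xi_\lambda^{-2}$, which screens solutions on the scale $\xi_\lambda$.

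Screening competes with the resonant traps, whose depth is close to $\ell_\lambda$. A box of side $\xi_\lambda$ contains about $N=p\xi_\lambda^d$ obstacles. The traps at relative distance $2^{-j}$ from $\ell_\lambda$ are $\kappa2^{-j}$ times as numerous as the obstacles, and scatter $2^j$ times as strongly. Their total strength, relative to the obstacles, is therefore $\kappa\log N$. This explains \eqref{eq:h2}. For Pareto traps, however, $\kappa\log N\to\infty$ as $\lambda\to0$. Theorem \ref{thm:1} holds because traps just above and just below the resonant depth scatter with opposite signs.
\end{remark}

\subsection{Outline of the proof}
There are four steps in the proof of Theorem \ref{thm:1}:
\begin{enumerate}[leftmargin=1.2cm]
\item For fixed $\lambda$, we rewrite \eqref{eq:eig} as a system of point scatterers in a background of mass $\xi_\lambda^{-2}$;
\item We construct a landscape-dependent norm in which the weak scatterers cancel, and so act as a contraction;
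\item We deduce a Wegner estimate whose constants, on the scale $\xi_\lambda$, do not depend on $\lambda$;
\item A multiscale argument gives exponential decay at the fixed energy $\lambda$, and averaging over one trap gives pure point spectrum.
\end{enumerate}
Step (1) is the classical multiple-scattering formalism. The effective mass plays the role of the self-energy in \cite{Elg09}; for localisation with point scatterers on a fixed lattice, see \cite{HKK05}. Step (4) adapts \cite{FS83,vDK89} and \cite{DLS85,SW86}. The main new ingredients are steps (2) and (3). For Theorem \ref{thm:2} they can be replaced by a fractional moment bound in the manner of \cite{AM93,Aiz94}. Theorem \ref{thm:3} uses subharmonicity, as in \cite{CS83}, and a result of Mountford and Mourrat \cite{MM15}.

In Section \ref{sec:two} we derive the main results from two fixed-energy statements about the landscape, which we prove in Section \ref{sec:three}.

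\section{The BTM in a screening trapping landscape}\label{sec:two}

We say that $\lambda$ is \textit{$\gamma$-screened} if every polynomially bounded $f$ that solves \eqref{eq:eig} outside a finite set satisfies $\limsup|x|^{-1}\log|f(x)|\le-\gamma$. This property is unaffected by changing finitely many traps.

Let $\rho(u)=\kappa(u)/(uL(u))$ be the density of $\sigma_0$. For $\ell\ge1$ and $\eps\in(0,1]$, and with $p:=1/L(\ell)$, consider the conditions
\begin{align*}
\mathrm A(\ell,\eps):&\qquad u\rho(u)\le\eps p\max\{1,(\ell/u)^{1/4}\}\quad\text{for all }u\ge1;\\
\mathrm B(\ell,\eps):&\qquad \ell\ge4\quad\text{and}\quad u^2|\rho'(u)|\le4\eps p\quad\text{for all }u\in[\ell/4,2\ell].
\end{align*}
The two statements proved in Section \ref{sec:three} are the following.

\begin{proposition}[Screening with a logarithmic loss]\label{prop:crude}
Let $d\ge2$ and $p_0\in(0,1)$. There are $\eps_1,c>0$, depending only on $d$ and $p_0$, with the following property. Let $\lambda\in(0,2]$ and $p=1/L(3/\lambda)$, and if $d=2$ assume that $p\ge p_0$. If $\mathrm A(3/\lambda,\eps_1/\log(e/p))$ holds, then $\lambda$ is almost surely $c\sqrt p$-screened.
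\end{proposition}

\begin{proposition}[Screening at low energy]\label{prop:fine}
Let $d\in\{2,3\}$ and $0<\gamma_0<\sqrt{2d}$. There are $\eps_2>0$ and $\xi_*>1$, depending only on $d$ and $\gamma_0$, with the following property. If $\xi_\lambda\ge\xi_*$, and $\mathrm A(\ell_\lambda,\eps_2)$ and $\mathrm B(\ell_\lambda,\eps_2)$ hold, then $\lambda$ is almost surely $(\gamma_0/\xi_\lambda)$-screened.
\end{proposition}

\subsection{Preliminary properties of random operators}

\begin{lemma}[Spectral averaging]\label{lem:avg}
Let $B$ be a positive definite matrix on a finite set $D\subset\Z^d$, or let $B=-\Delta$ on $\Z^d$. Let $\nu_x$ be the spectral measure of $\sigma^{-1/2}B\sigma^{-1/2}$ at $\delta_x$. With the other traps fixed, every Borel set $I\subset(0,\infty)$ satisfies
\[ \int_1^\infty\nu_x(I)\,\frac{d\sigma_x}{\sigma_x}\le\int_I\frac{d\lambda}{\lambda}. \]
\end{lemma}
\begin{proof}
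For finite $D$, the eigenvalues $\lambda_i$ are non-increasing in $v=\log\sigma_x$, and first-order perturbation theory gives $\nu_x(I)=-\sum_i\ind_I(\lambda_i)\,\partial_v\log\lambda_i$ for almost every $v$. Varying $\sigma_x$ is a rank-one perturbation of $B-\lambda\sigma$, so each level $\lambda$ is crossed at most once. The claim follows by a change of variables. On $\Z^d$, the measure $\nu_x$ is the weak limit of its analogues for the restrictions $-\Delta_D$. Fatou's lemma gives the claim for open $I$, and outer regularity gives it in general.
\end{proof}

For $B=-\Delta$ we have $\nu_x(\{0\})=0$, since there are no non-zero harmonic functions in $\ell^2$. Hence, for a jointly measurable random set $\mathcal N\subset[0,\infty)$,
\begin{equation}\label{eq:null}
\mathcal N\text{ is a.s.\ Lebesgue-null and does not depend on }\sigma_x\quad\Longrightarrow\quad\nu_x(\mathcal N)=0\ \text{ a.s.}
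\end{equation}

\begin{lemma}[A multiplicative Wegner estimate]\label{lem:weg}
Assume $\mathrm A(\ell,1)$. Let $B$ be a deterministic positive definite matrix on a finite set $D$, and let $\lambda>0$ and $h\in(0,1/2]$. With probability at least $1-Cph^{3/4}(|D|+\lambda\ell\tr B^{-1})$,
\[ \|B^{1/2}(B-\lambda\sigma)^{-1}B^{1/2}\|\le2/h . \]
\end{lemma}
\begin{proof}
The matrix has eigenvalues $\lambda_i/(\lambda_i-\lambda)$. So it is enough to bound $\sum_x\bE\nu_x(I)$, the expected number of $\lambda_i$ in $I=[\lambda-h\lambda,\lambda+h\lambda]$. By Lemma \ref{lem:avg}, $\bE[\nu_x(I);\sigma_x\ge h\ell]\le Cph^{3/4}$. Also,
\[ \nu_x(I)\le2\lambda\int s^{-1}\nu_x(ds)=2\lambda\sigma_xB^{-1}(x,x)\quad\text{and}\quad\bE[\sigma_x;\sigma_x<h\ell]\le Cp\ell h^{3/4}.\qedhere \]
\end{proof}

We use multiscale analysis in the following abstract form. Attach independent random data to the points $z\in\Z^d$. Suppose we are given events $\mathcal G_z$ for each $z$, and $\mathcal W(\Lambda,W)$ for each cube $\Lambda$ and $W\ge1$, which are determined by the data within sup-distance $2$ of $z$ and of $\Lambda$ respectively. Call $F:\Z^d\to[0,\infty)$ \textit{admissible} if it is polynomially bounded and, for all $z$ and $\Lambda$ avoiding some finite set,
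\begin{align}
F(z)&\le\sup_{y\ne z}e^{-\gamma|y-z|}F(y)&&\text{if }\mathcal G_z\text{ occurs},\label{eq:G}\\
\max_\Lambda F&\le W\sup_{y\notin\Lambda}e^{-\gamma\dist(y,\Lambda)}F(y)&&\text{if }\mathcal W(\Lambda,W)\text{ occurs}.\label{eq:W}
\end{align}

\begin{proposition}[Multiscale criterion]\label{prop:msa}
For $0<\gamma'<\gamma$ and $A\ge1$ there is a $\delta=\delta(d,\gamma,\gamma',A)>0$ with the following property. Suppose that, for all $z$, $\Lambda$ and $W$,
\[ \bP(\mathcal G_z^c)\le\delta\quad\text{and}\quad\bP(\mathcal W(\Lambda,W)^c)\le A|\Lambda|^AW^{-1/A}. \]
Then, almost surely, every admissible $F$ satisfies $\sup_ze^{\gamma'|z|}F(z)<\infty$.
\end{proposition}
\begin{proof}
Take $R_0$ large, and set $R_{k+1}:=R_k^{3/2}$ and $W_k:=e^{\gamma'R_k/2}$. Write $\mathbb B(z,R)$ for the closed Euclidean ball. Call $z$ \textit{$0$-good} if $\mathcal G_y$ occurs for all $y\in\mathbb B(z,R_0)$. Call it \textit{$(k+1)$-good} if
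\begin{enumerate}[label=(\roman*)]
\item any two $k$-bad points of $\mathbb B(z,R_{k+1})$ are within distance $5R_k$; and
\item $\mathcal W(y+[-5R_k,5R_k]^d,W_k)$ occurs for all $y\in\mathbb B(z,R_{k+1})$.
\end{enumerate}
By induction, $k$-goodness is determined by the data in $\mathbb B(z,2R_k)$. So $\pi_k:=\sup_z\bP(z\text{ is $k$-bad})$ satisfies
\[ \pi_{k+1}\le CR_k^{3d}\pi_k^2+CR_k^CW_k^{-1/A}. \]
Choosing $R_0$ large and then $\delta$ small, we get $\pi_k\le R_k^{-7d}$ for all $k$.

We claim that, if $z$ is $k$-good and $\mathbb B(z,2R_k)$ avoids the exceptional set of $F$, then
\begin{equation}\label{eq:jump}
F(z)\le\sup_{|y-z|>R_k}e^{-\gamma^{(k)}|y-z|}F(y),
\end{equation}
where $\gamma^{(0)}=\gamma$ and $\gamma^{(k+1)}=\gamma^{(k)}-CR_k^{-1/2}$. For large $R_0$ all these rates exceed $\gamma'$. Since $F$ is polynomially bounded, the suprema are attained. The case $k=0$ follows by iterating \eqref{eq:G}.

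For the inductive step, assume $F(z)>0$, and let $\Lambda$ be a cube as in (ii) containing all $k$-bad points of $\mathbb B(z,R_{k+1})$. Starting from $z$, move repeatedly to a maximiser of \eqref{eq:jump} if the current point is outside $\Lambda$, and to a maximiser of \eqref{eq:W} otherwise. Stop on leaving the ball. Each step bounds the old value of $F$ by a factor times the new value. A step from $\Lambda$ has factor at most $W_k$ and ends outside $\Lambda$, and every other step has factor at most $W_k^{-2}$. Hence the chain does leave the ball, at a point $y$ say, and the factors accumulated between its first and last visits to $\Lambda$ have product at most one. By the triangle inequality,
\[ F(z)\le W_k\,e^{\gamma\diam\Lambda}\,e^{-\gamma^{(k)}|y-z|}F(y). \]
As $|y-z|>R_{k+1}$, this proves the claim.

By the Borel--Cantelli lemma, almost surely every $z$ with $3R_k\le|z|\le3R_{k+1}$ is $k$-good, for all large $k$. So for each $z$ outside some ball there is a $y\ne z$ with $F(z)\le e^{-\gamma'|y-z|}F(y)$. We iterate this. If the chain enters the ball, we obtain the required bound. If it never does, polynomial boundedness forces $F(z)=0$.
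\end{proof}

\subsection{Proving the main results}
In this subsection we assume Propositions \ref{prop:crude} and \ref{prop:fine}.

\medskip\noindent\textbf{Step 1: Screening at each energy.}
Let $\eps_0\le1/10$. Suppose \eqref{eq:h1} holds on $[u_0,\infty)$ and put $\tilde L:=L$, or suppose \eqref{eq:h2} holds there and put $\tilde L:=L\log(eL)$. In both cases $u\rho(u)\le\eps_0/\tilde L(u)$ and $0\le u\tilde L'/\tilde L\le1/5$ on $[u_0,\infty)$. Therefore
\[ u\rho(u)\le\eps_0\max\{1,(\ell/u)^{1/4}\}/\tilde L(\ell)\quad\text{for all }u\ge1. \]
This holds for every $\ell\ge1$ if $u_0=1$. Otherwise it holds for all large $\ell$, because $\rho$ is bounded on $[1,u_0]$ and $\ell^{1/4}/\tilde L(\ell)\to\infty$. Under \eqref{eq:h1}, the identity $u^2\rho'=(u\kappa'-\kappa-\kappa^2)/L$ also gives $\mathrm B(\ell,\eps_0)$ for $\ell\ge4u_0$. Finally, if $u_0=1$ or $\lambda$ is small, then
\begin{equation}\label{eq:L3}
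L(3/\lambda)\le3g_{\xi_\lambda}L(\ell_\lambda)\le3\xi_\lambda^2 .
\end{equation}

In the setting of Theorem \ref{thm:2} we apply Proposition \ref{prop:crude}. In the setting of Theorem \ref{thm:1} we apply Proposition \ref{prop:fine} with $\gamma_0=1$. This covers all small $\lambda$. If $u_0=1$ it covers all $\lambda$ with $\xi_\lambda\ge\xi_*$, since then $\ell_\lambda\ge L(\ell_\lambda)=\xi_\lambda^2/g_{\xi_\lambda}\ge4$ once $\xi_*$ is large. The remaining $\lambda$ are covered by Proposition \ref{prop:crude} with $p_0=1/(3\xi_*^2)$, after decreasing $\eps_0$. By \eqref{eq:L3}, in every case
\begin{equation}\label{eq:scr}
\text{each }\lambda\in(0,\lambda_0]\text{ is almost surely }(c/\xi_\lambda)\text{-screened,}
\end{equation}
where $\lambda_0>0$, and $\lambda_0=2$ if $u_0=1$.

\medskip\noindent\textbf{Step 2: Pure point spectrum.}
Let $\nu_{x,y}$ denote the spectral measures of $\sigma^{-1/2}(-\Delta)\sigma^{-1/2}$, which is unitarily equivalent to $\cL$.

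\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
Let $\mathcal N$ be the set of $\lambda\in(0,\lambda_0]$ that are not $(c/\xi_\lambda)$-screened. The corresponding set of pairs $(\lambda,\sigma)$ is the projection of a Borel set, and so is universally measurable. By \eqref{eq:scr}, Fubini's theorem and \eqref{eq:null}, almost surely $\nu_x(\mathcal N)=0$ for all $x$. In particular $\mathcal N$ contains no eigenvalue, so all eigenfunctions with $\lambda\le\lambda_0$ decay at the stated rate.

For $\nu_x$-almost every $\lambda$, the function $f(y):=\sigma_y^{-1/2}\frac{d\nu_{x,y}}{d\nu_x}(\lambda)$ solves \eqref{eq:eig} and has $f(x)\neq0$. It is also polynomially bounded for almost every $\lambda$, since $\int|f(y)|^2d\nu_x\le1$ for all $y$. If $\lambda\in(0,\lambda_0]\setminus\mathcal N$, then $f$ decays exponentially, and so does $\sigma f=-\Delta f/\lambda$. Thus $f\in\ell^2(\sigma)$ and $\lambda$ is an eigenvalue. Hence, on $[0,\lambda_0]$, each $\nu_x$ is carried by the countable set of eigenvalues.

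If an atom of $\nu_x$ is a multiple eigenvalue, then it has an eigenfunction vanishing at $x$. It is then an eigenvalue of the restriction of $\cL$ to $\Z^d\setminus\{x\}$. Those eigenvalues form a countable set that does not depend on $\sigma_x$. By \eqref{eq:null}, almost surely every eigenvalue is simple.
\end{proof}

Corollary \ref{cor:4} is a special case. For Corollary \ref{cor:5}, note that $\partial_tf_t+i\sqrt\cL f_t$ is an orbit of the unitary group $e^{it\sqrt\cL}$. As the spectrum is pure point, this orbit is precompact in $\ell^2(\sigma)$. For real data it follows that $\{\sigma^{1/2}\partial_tf_t\}_t$ and $\{\nabla f_t\}_t$ are precompact in $\ell^2$, because $\sqrt\cL f\mapsto\nabla f$ is a multiple of an isometry. Precompact sets have uniformly small tails.

\medskip\noindent\textbf{Step 3: The decay rate is deterministic.}
For $z\in\mathbb C\setminus[0,\infty)$ let
\[ G(x,y;z):=(\sigma_x\sigma_y)^{-1/2}\int\frac{\nu_{x,y}(ds)}{s-z}, \]
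so that $G(\cdot,y;z)$ is the unique solution in $\ell^2(\sigma)$ of $(-\Delta-z\sigma)G=\delta_y$. This Cauchy transform is positive for $z<0$, so its boundary values are finite and non-zero almost everywhere. The ratio $\psi_y(x;z):=G(x,y;z)/G(y,y;z)$ does not depend on $\sigma_y$, and hence neither does
\[ \chi_y(\lambda,\sigma):=-\limsup_{|x|\to\infty}|x|^{-1}\log|\psi_y(x;\lambda+i0)| . \]
Let $\sigma'$ be obtained from $\sigma$ by resampling $\sigma_y$. The resolvent identity reads
\[ G_\sigma(x,0;z)-G_{\sigma'}(x,0;z)=z(\sigma_y-\sigma'_y)\,G_{\sigma'}(x,y;z)\,G_\sigma(y,0;z). \]
For almost every $\lambda$, it gives $\chi_y\ge\min\{\chi_0(\lambda,\sigma),\chi_0(\lambda,\sigma')\}$ almost surely. Given the traps away from $y$, the left side is constant and the two terms on the right are i.i.d., so $\chi_y\ge\chi_0$. By symmetry all the $\chi_y$ agree. By ergodicity they equal a deterministic number $\chi(\lambda)$.

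By \eqref{eq:null}, almost surely $\chi_y(\lambda,\sigma)=\chi(\lambda)$ at every atom $\lambda$ of $\nu_y$. At such an atom $\psi_y(\cdot\,;\lambda+i0)=\varphi/\varphi(y)$, where $\varphi$ is the eigenfunction. This proves the first claim of Theorem \ref{thm:3}.

\medskip\noindent\textbf{Step 4: Completion of the proof of Theorem \ref{thm:3}.}
On the upper half-plane, $F_x(k):=kG(x,0;k^2)$ is the Cauchy transform of a signed measure of total variation at most one. Let $\varpi$ be harmonic measure seen from $i\sqrt\lambda$. By the Kolmogorov--Smirnov theorem \cite[Chapter 3]{Dur70}, $F_x$ lies in the Hardy class $H^{1/2}(\varpi)$, with
\[ \sup_x\int|F_x|^{1/2}d\varpi<\infty\quad\text{and}\quad\log|F_x(i\sqrt\lambda)|\le\int\log|F_x|\,d\varpi . \]
So $M:=\sum_x(1+|x|)^{-d-1}|F_x|^{1/2}$ is $\varpi$-integrable, and $|F_x|\le M^2(1+|x|)^{2d+2}$.

This has two consequences. First, $G(\cdot,0;s+i0)$ is polynomially bounded for almost every $s$, and it solves \eqref{eq:eig} at energy $s$ away from the origin. After changing $\chi$ on a null set, which is harmless by \eqref{eq:null}, we therefore have $\chi\ge0$, and $\chi(s)\ge c/\xi_s$ for $s\le\lambda_0$. If $d=3$ and $\kappa+u|\kappa'|\to0$, then Proposition \ref{prop:fine} gives in the same way
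\begin{equation}\label{eq:low}
\chi(s)\ge(\sqrt6-o(1))/\xi_s\quad\text{as }s\to0 .
\end{equation}
Second, Fatou's lemma applies to $|x|^{-1}\log|F_x|$. Substituting $k^2=\theta\lambda$, it yields
\begin{equation}\label{eq:up}
\int_0^\infty\frac{\chi(\theta\lambda)\,d\theta}{\pi\sqrt\theta(1+\theta)}\le\chi_-(\lambda):=-\limsup_{|x|\to\infty}|x|^{-1}\log G(x,0;-\lambda).
\end{equation}

Now let $d\ge3$. Let $Z$ be simple random walk, $q$ its probability of never returning to its starting point, and $\tau_n$ the time at which its first coordinate reaches $n$. The main theorem of \cite{MM15} states that, for any non-negative i.i.d.\ potential $\sigma$, integrable or not, the almost sure limit
\[ a_\lambda:=-\lim_{n\to\infty}\frac1n\log E_0\Big[e^{-\lambda\sum_{i<\tau_n}\sigma_{Z_i}}\Big] \]
satisfies
\[ a_\lambda^2\le(2d+o(1))\,I_\lambda\quad\text{as }\lambda\to0,\qquad I_\lambda:=\bE\bigg[\frac{q(1-e^{-\lambda\sigma_0})}{1-(1-q)e^{-\lambda\sigma_0}}\bigg]. \]
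In the random walk expansion of $G(x,0;-\lambda)$, each visit to $y$ has weight $(1+\lambda\sigma_y)^{-1}\ge e^{-\lambda\sigma_y}$. So the expectation defining $a_\lambda$ is at most $\sum_{x:\,x_1=n-1}G(x,0;-\lambda)$, and $\chi_-(\lambda)\le a_\lambda$.

By Step 1, $I_\lambda\le\bE\min\{\lambda\sigma_0,1\}\le C/L(1/\lambda)$. Since $\xi_{\theta\lambda}^2\asymp L(1/\lambda)$ for $\theta\in[1,2]$, the second claim of the theorem follows. If $\kappa\to0$, then $g_r\to1/q$ and slow variation give $I_\lambda\sim q/L(1/\lambda)\sim\xi_{\theta\lambda}^{-2}$ for each $\theta>0$. For $d=3$, the mean of $\xi_\lambda\chi(\theta\lambda)$ under the probability measure in \eqref{eq:up} is then at most $\sqrt6+o(1)$. By \eqref{eq:low} and dominated convergence, the mean of $(\sqrt6-\xi_\lambda\chi(\theta\lambda))_+$ tends to zero. Together these give the last claim. \qed

\section{The trapping landscape}\label{sec:three}

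We prove Propositions \ref{prop:crude} and \ref{prop:fine} by dividing $\Z^d$ into cubic \textit{cells} $Q_z$, $z\in\Z^d$, and verifying the criterion of Proposition \ref{prop:msa}. The data attached to $z$ are the traps in $Q_z$.

\subsection{Deep traps as obstacles}
Here we prove Proposition \ref{prop:crude}. Let $\ell=3/\lambda$ and $O:=\{x:\sigma_x>\ell\}$, a set of density $p$. Let $p_1=p_0$ if $d=2$, and let $p_1$ be a small constant if $d\ge3$. The cells have side $m$, where $m:=\lceil1/p\rceil$ if $p<p_1$, and otherwise $m$ is a large constant depending on $p_1$. Thus $m$ may be assumed as large as we wish. Unless indicated, constants depend only on $d$. For a solution $f$ as in the definition of screening, set
\[ F(z):=\max_{Q_z}|f|^{1/\sqrt m}. \]
It is enough to verify the criterion with $\gamma$ and $A$ depending only on $d$, since $f$ then decays at rate $c/\sqrt m$. Write $H_D:=-\Delta_D-\lambda\sigma$.

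\smallskip\noindent\textit{The events $\mathcal W$.} Let $D$ be the union of the $n=|\Lambda|$ cells indexed by $\Lambda$. Apply Lemma \ref{lem:weg} with $B=-\Delta_D$, for which $\|B^{-1}\|\le C|D|$, and with $h=W^{-\sqrt m/2}$. Outside an event of probability $C|D|^2h^{3/4}$ we have $\|H_D^{-1}\|\le C|D|/h$, and so
\[ \max_D|f|\le C|D|^2h^{-1}\max_{\partial D}|f|, \]
where $\partial D$ is the outer boundary. If $W\ge Cn^2$, this implies \eqref{eq:W} for any $\gamma\le1$, and the exceptional probability is at most $Cn^2/W$. For smaller $W$ we take the empty event.

\smallskip\noindent\textit{The events $\mathcal G$.} Now let $D$ be the union of the $3^d$ cells around $Q_z$. Let $h_x$ be the probability that simple random walk from $x$ hits $O$ before time $m$. We claim that $\min_Dh_x\ge c_1$ with probability close to one, for some $c_1=c_1(d)\in(0,1/2]$. We have $1-\bE h_x=E[(1-p)^{\mathcal R}]$, where $\mathcal R$ is the number of sites visited before time $m$. If $p\ge p_1$, this decays faster than any power of $m$, and Markov's inequality suffices.

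If $p<p_1$, transience gives $\bE h_x\ge2c_1$. Reveal the sites one at a time. The martingale increments of $h_x$ have the form $(\ind_O(y)-p)\eta_y$, where $\eta_y$ is predictable and lies between zero and the probability of hitting $y$ before time $m$. Hence $\sum_y\eta_y^2\le\sum_{i,j<m}P_0(Z_{i+j}=0)\le C\sqrt m$. The inequality $Ee^{-\theta(X-EX)}\le e^{\theta^2EX^2/2}$, valid for $X,\theta\ge0$, then gives $\bP(h_x<c_1)\le e^{-c\sqrt m}$. This proves the claim.

We work on the larger event that, from each $x\in D$, the walk hits $O\cup D^c$ before time $m$ with probability at least $c_1$. This event is determined by $O\cap D$. Let $G_O:=(-\Delta_D-\lambda\sigma\ind_O)^{-1}$. Since $|1-\lambda\sigma_x|\ge2$ on $O$, the Neumann series bounds $|G_O|$ by the Green function of the walk killed on leaving $D$, and with probability $1/2$ at each visit to $O$. Let $\mu=c_2/\sqrt m$ with $c_2$ small. By Cauchy--Schwarz, $E_x[e^{\mu|Z_m-x|};\text{ survival}]\le1-c$. Summing over blocks of $m$ steps gives $\sum_ye^{\mu|x-y|}|G_O(x,y)|\le Cm$. With $s:=1-1/\log|D|$, H\"older's inequality yields
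\begin{equation}\label{eq:row}
\max_x\sum_y\big(e^{\mu|x-y|}|G_O(x,y)|\big)^s\le C_1m .
\end{equation}

Condition on $O$ and on the traps in $O$. The variables $w_x:=1/(\lambda\sigma_x)$, $x\in D\setminus O$, are then independent. By condition $\mathrm A$, their density on $[1/3,\infty)$ is at most $C\eps pw^{-3/4}/(1-p)$, where $\eps=\eps_1/\log(e/p)$. Hence
\[ \eta:=\sup_{\zeta\in\mathbb R}\bE|w_x-\zeta|^{-s}\le\frac{C\eps p}{(1-p)(1-s)}\le\frac{C'\eps_1}{(1-p)m}, \]
where $C'$ also depends on $p_1$ and on the constant chosen for $m$.

Suppose $1-p\ge\sqrt{\eps_1}$, so that $C_1m\eta\le1/2$ for small $\eps_1$. We have $H_D^{-1}=G_O+G_OMG_O$, where $M:=(w-G_O)^{-1}$ on $D\setminus O$. By the Schur complement formula,
\[ M(x,x)=\frac1{w_x-\zeta},\qquad M(x,y)=M(x,x)\sum_{x'\ne x}G_O(x,x')M^{(x)}(x',y)\quad(y\ne x). \]
Here $M^{(x)}$ is the analogue of $M$ with $x$ deleted, and neither it nor $\zeta$ depends on $w_x$. Induction on the number of sites, using \eqref{eq:row}, gives $\sum_y\bE(e^{\mu|x-y|}|M(x,y)|)^s\le2\eta$. Therefore
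\[ \bE|H_D^{-1}(x,y)|^s\le Cme^{-s\mu|x-y|}. \]
If instead $1-p<\sqrt{\eps_1}$, then $m$ is a constant, and $H_D^{-1}=G_O$ with probability at least $1-|D|\sqrt{\eps_1}$.

Let $\mathcal G_z$ be the event that $|H_D^{-1}(x,y)|\le e^{-\mu m/2}$ whenever $|x-y|\ge m$. In both cases, taking $m$ large and then $\eps_1$ small gives $\bP(\mathcal G_z^c)\le\delta$. On $\mathcal G_z$ we have $\max_{Q_z}|f|\le e^{-c_2\sqrt m/4}\max_{\partial D}|f|$, which gives \eqref{eq:G} with $\gamma=c_2/(8\sqrt d)$. This proves Proposition \ref{prop:crude}. \qed

\subsection{Traps as point scatterers}
The rest of the paper proves Proposition \ref{prop:fine}. Let $d\in\{2,3\}$, and fix $\gamma_0<\gamma'<\gamma<\gamma_1<\sqrt{2d}$. Constants now depend only on $d$ and these rates. Assume $\mathrm A(\ell,\eps)$ and $\mathrm B(\ell,\eps)$, where
\[ \xi:=\xi_\lambda,\qquad \ell:=\ell_\lambda,\qquad g:=g_\xi,\qquad p:=1/L(\ell)=g\xi^{-2},\qquad N:=p\xi^d=g\xi^{d-2}. \]
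We take $\xi$ large, so that $p$ is small and $N$ is large. The cells are $Q_z:=\lceil\xi\rceil z+[0,\lceil\xi\rceil)^d$. Define
\[ \Gamma(x):=\xi^{d-2}(-\Delta+\xi^{-2})^{-1}(0,x)\quad\text{and}\quad K(x,y):=\Gamma(x-y)\ind_{\{x\ne y\}}, \]
so that $\Gamma(0)=N$. Define also
\[ Y_x:=p+\frac{\sigma_x}{\ell},\qquad t_x:=\frac1N\,\frac{Y_x}{1-Y_x},\qquad T:=\operatorname{diag}(t_x). \]
Almost surely no $Y_x$ equals one.

To a polynomially bounded $f$ we associate the \textit{charges} $q:=\xi^{2-d}(-\Delta+\xi^{-2})f$, so that $f=Nq+Kq$. If \eqref{eq:eig} holds at $x$, then $q_x=Y_xf(x)/N$, and so
\begin{equation}\label{eq:scat}
q_x=t_x(Kq)(x).
\end{equation}

We sort the sites by strength. Set $J_x:=0$ if $|1-Y_x|>1/2$, and $J_x:=j\ge1$ if $2^{-j-1}<|1-Y_x|\le2^{-j}$. Let $s(j):=2^j/N$, and define a strength, a radius and a weight by
\[ s_x:=s(J_x),\qquad r_x:=\min\{s_x,1\}^{1/12},\qquad\omega_x:=\min\{|t_x|,1\}\,r_x^{-1/4}. \]
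Then $|t_x|\le3s_x$ and $p/N\le\omega_x\le3$. If $J_x\ge1$, then also $|t_x|\ge s_x/2$.

\begin{lemma}[Moments of the scatterers]\label{lem:mom}
For each site $x$,
\begin{gather}
\xi^d\,\bP(J_x=j)\le C\eps/s(j)\quad(j\ge1),\qquad\xi^d\,\bE[|t_x|;J_x=j]\le C\quad(j\ge0),\label{eq:m1}\\
\xi^d\sum_{j\ge0}\big|\bE[t_x;J_x=j]\big|\le C(\eps+p).\label{eq:m2}
\end{gather}
\end{lemma}
\begin{proof}
Write $\theta=Nt_x=(1-Y_x)^{-1}-1$. By conditions $\mathrm A$ and $\mathrm B$, the density of $Y_x$ and its derivative are $O(\eps p)$ on $[1/2,3/2]$. For $j\ge1$, the range of $Y_x$ on $\{J_x=j\}$ is symmetric about one. Hence both $\bP(J_x=j)$ and $\bE[\theta;J_x=j]$ are $O(\eps p2^{-j})$.

On $\{Y_x<1/2\}$ we have $\theta=p+O(p^2+\sigma_x/\ell)$, and on $\{Y_x>3/2\}$ we have $\theta=-1+O(\ell/\sigma_x)$. By condition $\mathrm A$, these events have probabilities $1-O(p)$ and $p+O(\eps p)$, and $\bE\min\{\sigma_x/\ell,\ell/\sigma_x\}=O(\eps p)$. So $\bE[|\theta|;J_x=0]=O(p)$ and $\bE[\theta;J_x=0]=O(\eps p+p^2)$. The lemma follows, since $\xi^dp=N$.
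\end{proof}

The estimate \eqref{eq:m2} is the cancellation described in Remark \ref{rem:int}. To use it, we spread the charge at each site $x$ over a ball of radius about $\xi r_x$. In this subsection and the next, the inner product $\langle\cdot,\cdot\rangle$, the norms $\|\cdot\|$ and $\|\cdot\|_1$, and the convolution $*$ all refer to the measure giving mass $\xi^{-d}$ to each site.

\begin{lemma}[Smoothing the Green function]\label{lem:smooth}
The function $e^{\gamma_1|x|/\xi}\Gamma(x)$ has norms $\|\cdot\|$ and $\|\cdot\|_1$ at most $C$. For each $r\in[N^{-1/12},1]$ there are even functions $\mu^r$ and $b^r$, supported in $\{|x|\le\xi\}$, such that
\[ b^r=\Gamma-\mu^r*\Gamma,\qquad\|\mu^r\|_1\le1,\qquad\|\mu^r\|^2\le Cr^{-3},\qquad\|b^r\|^2\le Cr . \]
\end{lemma}
\begin{proof}
Let $\gamma_1<\gamma_2<\sqrt{2d}$, and let $\vartheta\in\mathbb R^d$ with $|\vartheta|\le\gamma_2/\xi$. For large $\xi$ and $k\in[-\pi,\pi]^d$,
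\[ \operatorname{Re}\Big(\xi^{-2}+1-\frac1d\sum_j\cos(k_j+i\vartheta_j)\Big)\ge c(\xi^{-2}+|k|^2). \]
As $d\le3$, Parseval's identity gives $\|e^{\vartheta\cdot x}\Gamma\|\le C$. Using finitely many directions $\vartheta$, and then Cauchy--Schwarz, we obtain the first claim.

Let $G_n$ be the Green function of $-\Delta+\xi^{-2}$ in the ball $\{|x|<n\}$, with pole at the origin. Let $h_n$ be the exit distribution of the corresponding killed walk, a sub-probability measure on $\{n\le|x|<n+1\}$. Standard estimates for simple random walk give $h_n\le Cn^{1-d}$ and $\sum_xG_n(x)^2\le Cn^{4-d}$; see \cite[Sections 1.5--1.7]{Law91}. Let $b^r$ and $\mu^r$ be the averages of $\xi^{d-2}G_n$ and $\xi^dh_n$ over the integers $n\in[\xi r/4,\xi r/2]$. The identity is the strong Markov property. The bounds follow from $\mu^r\le Cr^{-d}$ and $\|b^r\|^2\le Cr^{4-d}$.
\end{proof}

Let $\Gamma_x$, $\mu_x$ and $b_x$ be the translates to $x$ of $\Gamma$, $\mu^{r_x}$ and $b^{r_x}$. Define a kernel $U$ by
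\begin{equation}\label{eq:dec}
K(x,y)=\langle\Gamma_x,\mu_y\rangle+\langle\mu_x,b_y\rangle+U(x,y).
\end{equation}
On the diagonal, $|U(x,x)|\le Cr_x^{-3/2}$. For $x\ne y$ we have $U(x,y)=U^{r_x,r_y}(x-y)$, where
\[ U^{r,r'}:=b^{r'}-\mu^r*b^{r'}=b^r-\mu^{r'}*b^r . \]
This function is supported in $\{|x|\le2\xi\}$. Its two expressions show that it is controlled by the smaller radius:
\begin{equation}\label{eq:U}
\|U^{r,r'}\|^2\le C\min\{r,r'\}\le C\sqrt{rr'} .
\end{equation}

\subsection{The weak scatterers act as a contraction}
Let $\alpha_x:=(\mu_x,b_x)\in\ell^2\oplus\ell^2$. We measure the charges in a cell by the norm
\[ \|q\|_z:=\Big\|\sum_{x\in Q_z}q_x\alpha_x\Big\|+\Big(\sum_{x\in Q_z}|q_x|^2/\omega_x\Big)^{1/2}, \]
and we set $M_z(q):=\sup_ye^{-\gamma|y-z|}\|q\|_y$. For $a\in(0,1]$ let $T_a:=\operatorname{diag}(t_x\ind_{\{s_x\le a\}})$.

\begin{proposition}[Contraction]\label{prop:con}
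Suppose $\eps+p$ is smaller than a suitable constant. For each $z$ and $a\in(0,1]$ there is an event $\mathcal S_z(a)$, determined by the cells within sup-distance $2$ of $z$ and of probability at least $1-Ca^{1/48}$, on which
\[ \|T_aKq\|_z\le\tfrac12M_z(q)\quad\text{for all }q\text{ with }M_z(q)<\infty. \]
\end{proposition}
\begin{proof}
Let $e(x):=\exp(\gamma_1|x-\lceil\xi\rceil z|/\xi)$, and define
\[ \Phi:=e^{-1}\sum_yq_y\alpha_y\quad\text{and}\quad\beta_x:=(e\Gamma_x,e\mu_x),\quad x\in Q_z . \]
By \eqref{eq:dec}, Lemma \ref{lem:smooth} and the fact that $\gamma<\gamma_1$,
\begin{equation}\label{eq:field}
(Kq)(x)=\langle\beta_x,\Phi\rangle+(Uq)(x),\qquad\|\Phi\|\le CM_z(q),\qquad\|\alpha_x\|+\|\beta_x\|\le Cr_x^{-3/2}.
\end{equation}

We first bound $Uq$. For a set of sites $E$, let $H(E):=\sum_{x\in E}\sum_{y\ne x}\omega_x\omega_yU(x,y)^2$. If $E\subseteq Q_z$, then Cauchy--Schwarz gives
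\begin{equation}\label{eq:Uq}
\sum_{x\in E}\omega_x|(Uq)(x)|^2\le C\Big(H(E)+\max_{x\in E}\omega_x^2r_x^{-3}\Big)M_z(q)^2 .
\end{equation}
From now on let $E:=\{x\in Q_z:s_x\le a\}$, so that the maximum is at most $Ca$. By \eqref{eq:m1},
\[ m_j:=\xi^d\,\bE[\omega_xr_x^{1/2};J_x=j]\le C\min\{s(j),1/s(j)\}^{1/48}. \]
Independence and \eqref{eq:U} then give
\begin{equation}\label{eq:H}
\bE H(E)\le C\sum_{i:\,s(i)\le a}m_i\sum_jm_j\le Ca^{1/48},\qquad\text{and likewise}\qquad\bE H(Q_z)\le C .
\end{equation}

Next consider the operators
\[ O_1:=\sum_{x\in E}t_x\,\alpha_x\otimes\beta_x,\qquad O_2:=\sum_{x\in E}\frac{t_x^2}{\omega_x}\,\beta_x\otimes\beta_x,\qquad O_3:=\sum_{x\in E}\frac{t_x^2}{\omega_x}\,\alpha_x\otimes\alpha_x . \]
On $E$ we have $|t_x|/\omega_x\le3r_x^{1/4}\le3$. The charges $(t_x\langle\beta_x,\Phi\rangle)_{x\in E}$ have norm $\|\cdot\|_z$ at most $(\|O_1\|+\|O_2\|^{1/2})\|\Phi\|$. For any $\psi$, the charges $(t_x\psi_x)_{x\in E}$ have norm at most $(\|O_3\|^{1/2}+3)(\sum_E\omega_x|\psi_x|^2)^{1/2}$. Taking $\psi=Uq$, we obtain
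\begin{equation}\label{eq:bracket}
\|T_aKq\|_z\le C\Big(\|O_1\|+\|O_2\|^{1/2}+\big(1+\|O_3\|^{1/2}\big)\big(H(E)+a\big)^{1/2}\Big)M_z(q).
\end{equation}

Each $O_i$ is a sum over $x\in Q_z$ of independent operators. The term indexed by $x$ has Hilbert--Schmidt norm at most $C|t_x|r_x^{-3}\ind_E(x)$. By \eqref{eq:m1},
\[ \bE\|O_i-\bE O_i\|_{\mathrm{HS}}^2\le C\xi^d\,\bE[t_x^2r_x^{-6};s_x\le a]\le C\sum_{j:\,s(j)\le a}s(j)^{1/2}\le Ca^{1/2}. \]
It remains to bound the means. On $\{J_x=j\}$, the vectors $\alpha_x$ and $\beta_x$ take deterministic values $\alpha_x^j$ and $\beta_x^j$. These are dominated by translates of a function with $\|\cdot\|_1\le C$. By Young's inequality, every $\Psi\in\ell^2\oplus\ell^2$ satisfies
\[ \sum_{x\in Q_z}\big(|\langle\alpha^j_x,\Psi\rangle|^2+|\langle\beta^j_x,\Psi\rangle|^2\big)\le C\xi^d\|\Psi\|^2 . \]
So $\sum_x\alpha_x^j\otimes\beta_x^j$ and its two analogues have norm at most $C\xi^d$, uniformly in $j$. Lemma \ref{lem:mom} now gives
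\[ \|\bE O_1\|\le C(\eps+p),\qquad\|\bE O_2\|+\|\bE O_3\|\le C\sum_{j:\,s(j)\le a}s(j)^{1/48}\le Ca^{1/48}. \]

Fix a small constant $c$. For $a\le c$, let $\mathcal S_z(a)$ be the event that $\|O_1\|$, $\|O_2\|$, $\|O_3\|$ and $H(E)$ are all at most $c$. The result follows from \eqref{eq:bracket} and Markov's inequality. For $a>c$ we take the empty event.
\end{proof}

\subsection{A scale-invariant Wegner estimate}
From now on $f$ is a solution as in the definition of screening, $q$ denotes its charges, and $F(z):=\|q\|_z$. The function $F$ is polynomially bounded. Matrix norms in this subsection are the usual Euclidean operator norms.

\begin{proposition}[Wegner estimate]\label{prop:weg}
Under the assumption of Proposition \ref{prop:con}, there are events $\mathcal W(\Lambda,W)$ which meet the requirements of Proposition \ref{prop:msa} and on which \eqref{eq:W} holds. The constant $A$ depends only on $d$ and the fixed rates.
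\end{proposition}
\begin{proof}
Let $D$ be the union of the $n=|\Lambda|$ cells indexed by $\Lambda$, and suppose \eqref{eq:scat} holds on $D$. Set $\|q\|_*:=\sup_ye^{-\gamma\dist(y,\Lambda)}\|q\|_y$, so that $M_z(q)\le\|q\|_*$ for $z\in\Lambda$. For each $v\ge1$ we construct an event of probability at least $1-Cn^2v^{-1/48}$ on which
\begin{equation}\label{eq:goal}
\|q\|_*\le(Cnv)^{C}\,\|q\ind_{D^c}\|_* .
\end{equation}
The proposition follows by solving $(Cnv)^C=W$ for $v$, and taking the empty event if the solution is less than one. All events below are determined by the cells within sup-distance $2$ of $\Lambda$.

\smallskip\noindent\textit{Eliminating the weak scatterers.} Let $a=1/v$ and $S:=\{x\in D:s_x>a\}$. Put $\Omega:=\sum_{x\in S}\omega_x$, and note that $\bE\Omega\le Cnv$ by \eqref{eq:m1}. We work on the event that
\[ \mathcal S_z(a)\text{ occurs for all }z\in\Lambda,\qquad\Omega\le v^2,\qquad H(D)\le v,\qquad\max_D|t_x|\le v . \]
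By Proposition \ref{prop:con}, \eqref{eq:m1} and \eqref{eq:H}, this fails with probability at most $Cnv^{-1/48}$.

The operator $\Pi:=\ind_DT_aK$ has norm at most $1/2$ with respect to $\|\cdot\|_*$, and \eqref{eq:scat} on $D\setminus S$ gives
\begin{equation}\label{eq:elim}
q=(1-\Pi)^{-1}(q\ind_S+q\ind_{D^c}).
\end{equation}
On $S$, equation \eqref{eq:scat} therefore becomes
\[ (T^{-1}-\tilde K)\,q|_S=\zeta,\qquad\tilde K:=K(1-\Pi)^{-1}|_{S\times S},\qquad\zeta:=K(1-\Pi)^{-1}(q\ind_{D^c})|_S . \]
With $D'=D\setminus S$, we have
\[ \tilde K=K_{SS}+K_{SD'}(T^{-1}_{D'}-K_{D'D'})^{-1}K_{D'S}. \]
So $\tilde K$ is real and symmetric, and it is determined by $S$ and the traps in $D'$. Off our event we define $\tilde K$ by this formula, or as zero if the inverse does not exist.

Write $|\psi|_\omega^2:=\sum_{x\in S}\omega_x|\psi_x|^2$. On $S$ we have $r_x^{-3}\le v^{1/4}$ and $|t_x|\le v\omega_x$. Summing \eqref{eq:field} and \eqref{eq:Uq} over the cells gives
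\[ |\zeta|_\omega^2\le C\big(v^{1/4}(\Omega+n)+H(D)\big)\|q\ind_{D^c}\|_*^2 . \]
Also, Cauchy--Schwarz gives $\|T\psi\|_*\le Cv(1+v^{1/8}\Omega^{1/2})|\psi|_\omega$ for $\psi$ supported on $S$. By \eqref{eq:elim}, it is therefore enough to show that, outside a further event of probability $Cn^2/v$, the matrix $V:=(T^{-1}-\tilde K)^{-1}$ exists and satisfies
\begin{equation}\label{eq:V}
|T^{-1}V\zeta|_\omega\le(Cnv)^C|\zeta|_\omega\quad\text{for all }\zeta .
\end{equation}

\smallskip\noindent\textit{The case $v\le N$.} Here $J_x\ge1$ on $S$, so $|t_x|$ and $\omega_x$ are at least $1/(2v)$ there. On $\{J_x\ge1\}$, the variable $1/t_x=N(1/Y_x-1)$ has density at most $Cp/N=C\xi^{-d}$. Condition on $S$ and on the traps in $D'$. The variables $(1/t_x)_{x\in S}$ are then independent, with density at most $\varrho:=C\xi^{-d}/\bP(s_x>a)$. Wegner's estimate \cite{Weg81}, for a fixed symmetric matrix with such an independent diagonal added, bounds the conditional probability of $\{\|V\|>v\}$ by $C\varrho|S|/v$. Since $\bE|S|\le Cn\xi^d\,\bP(s_x>a)$, we get $\bP(\|V\|>v)\le Cn/v$. This proves \eqref{eq:V}.

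\smallskip\noindent\textit{The case $v>N$.} Here $S=D$ and $\tilde K=K$, and we may lose powers of $N$. Let $G_D$ be the restriction of $(-\Delta+\xi^{-2})^{-1}$ to $D\times D$. Put $\Gamma_D:=\xi^{d-2}G_D=K+N$ and $B:=G_D^{-1}-\xi^{-2}$. By the Schur complement formula, the quadratic form of $B$ at $\phi$ is the minimum of
\[ \sum_x\tilde\phi(x)(-\Delta\tilde\phi)(x)+\xi^{-2}\sum_{x\notin D}\tilde\phi(x)^2 \]
over all extensions $\tilde\phi$ of $\phi$. Compare $\tilde\phi$ at each $x\in D$ with its value one side-length of $D$ further along a coordinate axis. Since this side-length is at most $Cn^{1/2}\xi$, we get $\xi^{-2}\le CnB$. Hence
\[ G_D^{-1}\le CnB\quad\text{and}\quad\tr B^{-1}\le Cng|D| . \]
Apply Lemma \ref{lem:weg} with $h=v^{-4}$. As $\lambda\ell=1/g$ and $p|D|\le CnN$, the exceptional probability is at most $Cn^2Nv^{-3}\le Cn^2/v$. Since $T^{-1}-K=\xi^{d-2}\big((\xi^{-2}+\lambda\sigma)^{-1}-G_D\big)$, we have
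\[ \Gamma_D^{1/2}V\Gamma_D^{1/2}=G_D^{-1/2}(B-\lambda\sigma)^{-1}G_D^{-1/2}-1, \]
and so this matrix has norm at most $Cnv^4$. Moreover $\Gamma_D\ge1/3$, so each column of $\Gamma_D^{-1/2}K=\Gamma_D^{1/2}-N\Gamma_D^{-1/2}$ has Euclidean norm at most $CN$. It follows that the entries of $\hat K:=K+KVK$ are bounded by $Cnv^6$. Finally, $T^{-1}V=1+\hat KT$, and Cauchy--Schwarz gives $|\hat KT\zeta|_\omega\le Cnv^7\Omega|\zeta|_\omega$. This proves \eqref{eq:V}.
\end{proof}

\subsection{The trapping landscape is screening}
We now choose the parameters.

\begin{proof}[Proof of Proposition \ref{prop:fine}]
The constant $A$ of Proposition \ref{prop:weg} does not depend on $\eps$, $\lambda$ or the trap distribution. Let $\delta=\delta(d,\gamma,\gamma',A)$ be given by Proposition \ref{prop:msa}. Fix $a$ so small that $\bP(\mathcal S_z(a)^c)\le\delta/2$, and define
\[ \mathcal G_z:=\mathcal S_z(a)\cap\{s_x\le a\text{ for all }x\in Q_z\}. \]
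Take $\xi_*$ so large that $N\ge1/a$. By \eqref{eq:m1}, the second event then fails with probability at most $C\eps/a$. This is at most $\delta/2$ if $\eps=\eps_2$ is small.

On $\mathcal G_z$, equation \eqref{eq:scat} reads $q=T_aKq$ on $Q_z$. So $F(z)\le\frac12M_z(q)$, which implies \eqref{eq:G}. Thus $F$ is admissible, and almost surely $F(z)=O(e^{-\gamma'|z|})$ for every such $f$. For $x\in Q_z$ outside a finite set,
\[ |f(x)|=N|q_x|/Y_x\le\sqrt3\,Np^{-1}F(z). \]
Hence $\lambda$ is $(\gamma'/\lceil\xi\rceil)$-screened. If $\xi_*$ is large, then $\gamma'/\lceil\xi\rceil\ge\gamma_0/\xi$, which completes the proof.
\end{proof}

\end{document}
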